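\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\calM{\mathcal M}
\newcommand\calX{\mathcal X}
\newcommand\calE{\mathcal E}
\newcommand\calD{\mathcal D}
\newcommand\calH{\mathcal H}
\newcommand\calR{\mathcal R}
\newcommand\calL{\mathcal L}
\newcommand\ep{\epsilon}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\bj{\mathbf j}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Hess}{Hess}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}

\title[The Weil-Petersson spectrum in large genus]{Quantization of the spectrum\\ of the Weil-Petersson Laplacian\\ in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

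\begin{abstract}
We study the Weil-Petersson Laplacian on the Riemann moduli space, and on all of its finite covers, as the genus tends to infinity. We prove that the part of the spectrum seen by bounded functions converges to the arithmetic progression $\frac2\pi\ZZ_{\geq0}$, and that the $n$-th level occurs at least as many times as there are partitions of $n$. The reason is that a slowly varying function on moduli space can vary only through the lengths of short geodesics. We deduce this from a rigidity theorem for unitary representations of the Lie algebra of vector fields on the circle.
\end{abstract}

\section{Introduction}
Ji, Mazzeo, M\"uller and Vasy \cite{JMMV} proved that the Weil-Petersson Laplacian on the moduli space $\calM_g$ of closed surfaces of genus $g$ is essentially self-adjoint, has discrete spectrum, and obeys Weyl's law. That law concerns high energies in a fixed genus, and does not locate any individual eigenvalue. This paper concerns bounded energies as $g\to\infty$. In this regime the operator turns out to be exactly solvable on the bulk of moduli space.

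We normalize the metric by $\la\mu,\nu\ra=\re\int_X\mu\bar\nu\,dA$, where $\mu,\nu$ are harmonic Beltrami differentials on the hyperbolic surface $X$. For each $g\geq3$ let $M_g$ be $\calM_g$ or any finite orbifold cover of it. Let $P$ be its volume measure, scaled to have mass one, and let $\Delta\geq0$ be the Friedrichs extension of its Laplacian. Throughout,
\[
c=2/\pi .
\]

\begin{thm}\label{main}
\begin{enumerate}[(a)]
\item Let $K\subset[0,\infty)$ be compact and contain no integer multiple of $c$. For any functions $f_g$ on $M_g$ with $|f_g|\leq1$,
\[
\|\mathbf 1_K(\Delta)f_g\|_{L^2(P)}\to0\quad\text{as }g\to\infty .
\]
\item For every $n\geq1$ and $\delta>0$, and all large $g$, the spectral projection of $\Delta$ for $(cn-\delta,cn+\delta)$ has rank at least $p(n)$, the number of partitions of $n$. These levels are seen by bounded functions of the lengths of short geodesics.
\end{enumerate}
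\end{thm}

\begin{cor}
Let $\Delta u_g=\lambda_gu_g$ with $\|u_g\|_{L^2}=1$ and $\lambda_g\to\lambda<\infty$. Then either $\lambda\in\frac2\pi\ZZ$ or $\|u_g\|_{L^1}\to0$. If $f_g$ and $\|\nabla f_g\|_{L^2}$ are uniformly bounded, then $\|e^{i\pi^2\Delta}f_g-f_g\|_{L^2}\to0$. Finally, $\limsup\lambda_1(\calM_g)\leq2/\pi$.
\end{cor}

The first statement follows from (a) with $f_g=\operatorname{sgn}u_g$, and the others are immediate from (a) and (b).

\begin{rem}
Theorem~\ref{main} does not locate the eigenvalues of eigenfunctions which concentrate on sets of measure $o(1)$, and it gives no upper bound for the multiplicity of any level, including zero. In particular we do not prove that $\lambda_1(\calM_g)$ is bounded away from zero.
\end{rem}

The geometric fact behind this theorem is that only a bounded number of the $6g-6$ directions in moduli space matter at bounded energy.

\begin{thm}\label{grad}
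Let $\Pi_A$ be the orthogonal projection onto the span of the gradients $\nabla\ell_\gamma$ of the lengths of closed geodesics with $\ell_\gamma\leq A$. If $f_g$ and $\Delta f_g$ are uniformly bounded, then
\[
\lim_{A\to\infty}\limsup_{g\to\infty}\int|\nabla f_g-\Pi_A\nabla f_g|^2\,dP=0 .
\]
\end{thm}

On a function of one short length, $\Delta$ acts asymptotically as
\begin{equation}\label{hyd}
\mathsf L=-c\,\ell\,\big(\partial_\ell^2+\coth(\ell/2)\,\partial_\ell\big).
\end{equation}
The substitution $u=y/\sinh(\ell/2)$ turns $\mathsf Lu=cnu$ into $-y''+y/4=ny/\ell$. This is the radial equation of the hydrogen atom, and is the source of the integers. Part (b) follows rather directly. The difficulty lies in showing that nothing else contributes. Around a thick point or a short geodesic, the surface looks like a disc or an annulus, and the vector fields on the ideal boundary act approximately on moduli space. In the limit we obtain a unitary representation of these vector fields, in which functions of bounded Dirichlet integral become vectors of finite $H^{3/2}$ energy. We prove in Theorem~\ref{witt} that every such vector is invariant.

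Work following \cite{JMMV} has treated a fixed genus: the asymptotics of the metric \cite{MS,MeZ}, Hodge theory on cusp edge spaces \cite{GS}, and quantum ergodicity \cite{BGH}. In large genus much is known about the volume \cite{MZ}, curvature \cite{Teo} and diameter \cite{CP,Wu} of $\calM_g$. The closest earlier result is the theorem of Mirzakhani and Petri \cite{MP} that the short lengths form a Poisson process, which we use throughout. We know of no earlier determination of a limit of eigenvalues of $\calM_g$.

Several ideas are borrowed. Lemma~\ref{gomes} is a quantitative form of Gomes' proof \cite{Go} that the Virasoro algebra has no nontrivial unitary lowest weight modules of central charge zero; compare \cite{FQS}. Lemma~\ref{boch} is a version of the Siu-Sampson formula \cite{Siu,Sa} for the K\"ahler metrics of Kirillov and Yur'ev \cite{KY}. Its use on an almost invariant vector follows Mok \cite{Mok}. The $H^{3/2}$ energy is that of Malliavin's diffusion \cite{Ma}, the limiting operator is of the type studied in \cite{AKR}, and the weights in \S5 come from Crum's transformation \cite{Cr}.

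The local geometry is set up in \S2. The rigidity theorem is proved in \S3, which can be read independently. Theorem~\ref{grad} is proved in \S4 and Theorem~\ref{main} in \S5.

\section{The geometry of the Weil-Petersson metric in large genus}
We usually omit the index $g$, and take all limits in $g$ along a fixed nonprincipal ultrafilter. Since the ultrafilter is arbitrary, this suffices for the theorems above. The symbol $o(1)$ refers to this limit, with all other parameters fixed. Constants never depend on $g$.

\subsection{Typical surfaces}
Let $N_A(X)$ be the number of primitive unoriented closed geodesics of length at most $A$. Let $\tau(X)$ be the least $A$ for which these geodesics fail to be simple and disjoint with connected complement. Set
\[
m(\ell)=(\cosh\ell-1)/\ell .
\]
Let $M^k$ be the space of points of $M$ together with $k$ ordered disjoint simple closed geodesics with connected complement. Write $\ell_1,\dots,\ell_k$ for their lengths, and lift the metric and the measure $P$ to $M^k$. We use the following facts from \cite[\S\S2--4]{MP}, which rest on \cite{Mi,MZ}.
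\begin{itemize}
\item The primitive lengths converge in law to a Poisson process with intensity $m\,d\ell$. Every moment of $N_A$ stays bounded, and $\tau\to\infty$ in probability.
\item On $M^k$, the distribution of $(\ell_1,\dots,\ell_k)$ has density at most $C\prod\ell_ie^{\ell_i}$.
\end{itemize}
We shall need weighted measures $P_q=\prod q_i(\ell_i)\,P$ on $M^k$, where the $q_i$ are smooth, positive and $O((1+\ell)^Ce^{-2\ell})$. Choose $R_g\to\infty$ with $P(\tau\leq R_g)\to0$, and define
\[
r=\min\{\sys,\ \tau/R_g,\ 1/\ell_1,\dots,1/\ell_k\},\qquad\Omega_\ep=\{r\geq\ep\},
\]
where $\sys$ is the systole. The sets $\Omega_\ep$ are compact. The two facts above, applied on $M^k$ and $M^{k+1}$, give
\begin{equation}\label{small}
P_q(r\leq\ep)\leq C\ep^2+o(1),\qquad P_q(\tau\leq R_g)=o(1)\qquad(\ep\leq1).
\end{equation}

Where $\sys\geq\ep$ we have $\sup|\mu|\leq C_\ep|\mu|$ for harmonic $\mu$, with $|\mu|$ on the right the Weil-Petersson norm, and $\mathrm{Ric}\geq-C_\ep$ \cite{Teo}. In particular $|\nabla\log\ell_\gamma|\leq C_\ep$ for every closed geodesic $\gamma$, so $|\nabla\log\tau|\leq C_\ep$. On $\Omega_\ep$, the distance between distinct lifts of geodesics of length at most $A$ tends to infinity. Indeed, two disjoint lifts at distance $D$ produce a figure eight, and hence a nonsimple closed geodesic, of length at most $2A+2D$.

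\subsection{Local models}
Let $Y$ be either the unit disc, or the annulus $\{\zeta=x+iy:|y|<\pi/2\}/\ell\ZZ$ with metric $|d\zeta|/\cos y$. Write the hyperbolic metric as $\rho|d\zeta|$. The \emph{core} of $Y$ is the origin or the circle $y=0$, and $d$ is the distance to it. Euclidean area is comparable to $e^{-2d}dA$. We put $\|\mu\|_Y^2=\int_Y|\mu|^2\,dx\,dy$.

Let $\calX$ be the space of points of $M^k$ together with an orientation preserving locally isometric covering $\pi:Y\to X$. In the annular case $\ell$ is variable and the core must map to a primitive geodesic. The fibre of $\calX\to M^k$ is the frame bundle of $X$ in the first case, and a union of circles in the second. A sequence of subsets of $\calX$ is \emph{admissible} if, for some fixed $\ep$, it lies over $\Omega_\ep$, satisfies $\ell\leq1/\ep$, and $\pi$ is injective on $\{d\leq D_g\}$ with $D_g\to\infty$. For annuli the last condition is automatic. All estimates in this subsection and the next are uniform on admissible sets.

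If points or geodesics $L$ in the hyperbolic plane are at mutual distances at least one, an area comparison gives
\begin{equation}\label{pack}
\sum_Le^{-s\,d(z,L)}\leq C_s\qquad(s>1).
\end{equation}
Hence $\|\pi^*\mu\|_Y\leq C|\mu|$. Moreover
\begin{equation}\label{fibre}
\int_{\text{fibre}}\|\pi^*\mu\|_Y^2\leq C|\mu|^2 .
\end{equation}
For the disc this follows from the invariance of Haar measure. For the annulus, where we integrate over geodesics of length at most $A$, it follows from \eqref{pack}, and it remains true with the larger weight $e^{-3d/2}dA$ in the norm.

Call $\nu=\rho^{-2}\bar\phi$ \emph{regular} if $\phi$ is holomorphic on $Y$ and smooth up to the boundary, and depends smoothly on $\ell$. Summing over the sheets of $\pi$ gives a harmonic differential $V_\nu=\pi_*\nu$ on $X$. By \eqref{pack}, $\sup|V_\nu|\leq C$.

Let $K=\pi^*(\pi^*)^\dagger$, acting on the Hilbert space with norm $\|\cdot\|_Y$. Let $K_Y$ be the same operator with $X$ replaced by $Y$. Then
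\begin{equation}\label{trace}
K-K_Y\to0\quad\text{in trace norm}.
\end{equation}
To see this, note that the kernel of $K$ is the Bergman kernel of $X$. This is a Poincar\'e series with terms of size $e^{-2d(\zeta,\gamma\zeta')}$. The terms absent from $K_Y$ have sum $o(1)$ locally uniformly, by \eqref{pack}. The kernel is bounded by $C_\ep$ on the diagonal, so the traces converge too. For positive operators, weak convergence and convergence of traces imply \eqref{trace} \cite[Chapter 2]{Si}. Since $\pi^*V_\nu=K(\rho^2\nu)$, we obtain
\begin{equation}\label{gram}
\|\pi^*V_\nu-\nu\|_Y=o(1),\qquad\la V_\nu,V_{\nu'}\ra=\re\int_Y\nu\bar\nu'\,dA+o(1).
\end{equation}

We next describe a tangent vector $v$ to $\calX$ lying over $\mu$. Represent it by hyperbolic metrics on a fixed surface with transverse-traceless velocity, and by coverings $\pi\circ w_t^{-1}$. The vector field $w=\dot w_0$ preserves area, is tangent to $\partial Y$, and solves $\bar\partial w=\pi^*\mu$. On the annulus it satisfies $w(\zeta+\ell)=w(\zeta)+\dot\ell$. Differentiating the boundary values of $w_t$ in the angular coordinate $\theta$ gives a vector field $\vartheta(v)$ on each boundary circle. The Maurer-Cartan equation
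\begin{equation}\label{MC}
d\vartheta(v_1,v_2)=-[\vartheta(v_1),\vartheta(v_2)]
\end{equation}
holds when paired with a smooth function $p$ on the circle. Indeed, for a family of boundary maps $h$, this pairing is the one-form $\oint p(h)\,\dot h\,dh$. The usual computation applies to it as a Young integral, because $h$ depends smoothly on parameters in $\mathcal C^{3/4}$ \cite{AB}.

As vertical coordinates $\vartheta_a(v)$ we take the three real Fourier coefficients of $\vartheta(v)$ of order at most one for the disc. For the annulus we take the mean of $\vartheta(v)$ on the lower circle. Give $\calX$ the metric $|\mu|^2+\sum\vartheta_a^2$, and the product of $P$ with the invariant measure on the fibres. The elliptic estimate for $\bar\partial$ with tangential boundary conditions reads
\begin{equation}\label{ell}
\|w\|_{H^1}+|\dot\ell|\leq C\Big(\|\pi^*\mu\|_Y+\sum|\vartheta_a(v)|\Big)\leq C|v|,
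\end{equation}
where $H^1$ is the Euclidean Sobolev space on a fundamental domain.

Along a path represented as above, the Levi-Civita derivative of a field of harmonic differentials is the harmonic projection of its ordinary derivative \cite{Ah,Tr}. Therefore
\begin{equation}\label{cov}
\la\nabla_vV_\nu,\mu'\ra=\re\int_Y\big(\calL_w\nu+\dot\ell\,\partial_\ell\nu\big)\,\overline{\pi^*\mu'}\,dA .
\end{equation}
Since $w$ preserves area, the Lie derivative is $\calL_w\nu=\rho^{-2}\,\overline{(w\phi'+2\phi\,\partial w)}$. Thus \eqref{cov} is bounded by $C(\|w\|_{H^1}+|\dot\ell|)\|\pi^*\mu'\|_Y$.

For the annulus about $\gamma$, the differential $\nu^0=c\cos^2y$ satisfies $V_{\nu^0}=\nabla\ell_\gamma$ and $\int|\nu^0|^2dA=c\ell$.

\begin{lem}\label{length}
On $\Omega_\ep$, for primitive geodesics of length at most $A$,
\begin{gather}
\la\nabla\ell_\gamma,\nabla\ell_{\gamma'}\ra=c\ell_\gamma\delta_{\gamma\gamma'}+o(1),\qquad\dv\nabla\ell_\gamma=c\ell_\gamma\coth(\ell_\gamma/2)+o(1),\label{l1}\\
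\sum_\gamma\frac{\la\mu,\nabla\ell_\gamma\ra^2}{c\ell_\gamma}\leq(1+o(1))|\mu|^2,\label{l2}\\
\big|\Hess\ell_\gamma(\mu,\cdot)-\tfrac c2\,a\,d\ell_\gamma\big|\leq C\|\pi^*\mu-a\nu^0\|_Y\qquad(a\in\RR).\label{l3}
\end{gather}
\end{lem}
\begin{proof}
Choose $D_g\to\infty$ so that the $D_g$-neighbourhoods of these geodesics are embedded and disjoint. Split $\la\mu,\nabla\ell_\gamma\ra=\re\int_Y\nu^0\,\overline{\pi^*\mu}\,dA$ at $d=D_g$. Apply Cauchy-Schwarz to the inner part, and \eqref{pack} with $s=3/2$ to the outer part. This gives \eqref{l2}, which with \eqref{gram} gives the first half of \eqref{l1}.

Write $\pi^*\mu=\bar\phi\cos^2y$ with $\phi=\sum\phi_\kappa e^{i\kappa\zeta}$, $\kappa\in\frac{2\pi}\ell\ZZ$, and put $\Phi=\sum\phi_\kappa e^{i\kappa\zeta}/(i\kappa-1)$. Wolpert's formulas \cite[Theorem 3.3]{Wo} state that $d\ell(\mu)=\ell\re\phi_0$ and
\[
\Hess\ell(\mu,\mu)=\frac1\pi\int_Y\big(2|\Phi|^2-\re\Phi^2\big)\cos^2y\,dx\,dy .
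\]
By \eqref{ell} and \eqref{cov} this form is bounded with respect to $\|\cdot\|_Y$. Its polarization at $(\nu^0,\cdot)$ is $\frac c2d\ell$, which gives \eqref{l3}. By \eqref{trace}, its trace on $T_XM$ tends to its trace on the square integrable harmonic differentials on $Y$. The latter is $\frac4\pi\sum_\kappa(1+\kappa^2)^{-1}=c\ell\coth(\ell/2)$.
\end{proof}

\subsection{Vector fields from the ideal boundary}
Let $\xi$ be a smooth vector field on the boundary of the disc, or on the upper circle of the annulus. It has an extension $\tilde\xi$ to $\overline Y$, vanishing on the lower circle, for which $\nu_\xi=\bar\partial\tilde\xi$ is regular. On the disc, $e^{in\theta}\partial_\theta$ extends to $i\zeta^{n+1}\alpha_n(|\zeta|^2)$. Here $\alpha_n=1$ for $n\geq-1$, and otherwise $\alpha_n(u)$ is the multiple of $\int_0^u(1-s)^2s^{-n-2}ds$ with $\alpha_n(1)=1$. On the annulus, $e^{i\kappa x}\partial_x$ extends to
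\[
\frac{e^{i\kappa x+\kappa(\pi/2-y)}}{I_\kappa}\int_{-\pi/2}^ye^{2\kappa s}\cos^2s\,ds,\qquad I_\kappa=\int_{-\pi/2}^{\pi/2}e^{2\kappa s}\cos^2s\,ds,
\]
and $\bar\partial$ of this is $\frac i2I_\kappa^{-1}e^{\kappa\pi/2}e^{i\kappa\bar\zeta}\cos^2y$.

We read off two facts. First, the fields $\cos n\theta\,\partial_\theta$ and $\sin n\theta\,\partial_\theta$ give differentials which are mutually orthogonal in $L^2(dA)$, with squared norms $O((1+n)^3)$. Second, on the annulus, the $\nu_\xi$ and their images under $\zeta\mapsto-\zeta$ span over $\RR$ all the Fourier modes orthogonal to $\nu^0$.

Let $Z_\xi$ be the vector field on $\calX$ lying over $V_{\nu_\xi}$ and having the vertical coordinates of $\tilde\xi$.

\begin{lem}\label{fields}
The following hold uniformly for $\xi,\eta$ in bounded subsets of $\mathcal C^\infty$. The field $Z_\xi$ is bounded, and so is the Lie derivative of the metric along it. Moreover
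\[
\dv Z_\xi=o(1),\qquad|[Z_\xi,Z_\eta]-Z_{[\xi,\eta]}|=o(1).
\]
For any fixed time, the flow of $Z_\xi$ takes admissible sets to admissible sets.
\end{lem}
\begin{proof}
Since $\vartheta_a(Z_\xi)$ is constant, the Lie derivative of the metric is
\[
v\mapsto2\la\nabla_vV_{\nu_\xi},\mu\ra+2\sum\vartheta_a(v)\,d\vartheta_a(Z_\xi,v).
\]
The first term is bounded by \eqref{ell} and \eqref{cov}. The second is bounded by \eqref{MC} and \eqref{ell}, because boundary values of $H^1$ fields lie in $H^{1/2}$.

The divergence is half the trace of this form. The second term contributes the trace of $\operatorname{ad}\vartheta(Z_\xi)$ compressed to the Fourier modes of order at most one (or to the constants), which is zero. By \eqref{trace}, the first term contributes, up to $o(1)$, a trace computed on $Y$ alone. This is a continuous linear functional of $\xi$ which is invariant under rotations and under $\theta\mapsto-\theta$. It therefore vanishes.

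By \eqref{gram} and \eqref{ell}, the field $w$ associated to $Z_\xi$ satisfies $\|w-\tilde\xi\|_{H^1}+|\dot\ell|=o(1)$. Hence \eqref{MC} shows that the vertical coordinates of $[Z_\xi,Z_\eta]$ tend to those of $Z_{[\xi,\eta]}$. The image of the bracket in $T_XM$ is $\nabla_{Z_\xi}V_{\nu_\eta}-\nabla_{Z_\eta}V_{\nu_\xi}$. By \eqref{cov}, up to $o(1)$ this pairs with $\pi^*\mu'$ as does
\[
\calL_{\tilde\xi}\nu_\eta-\calL_{\tilde\eta}\nu_\xi=\bar\partial[\tilde\xi,\tilde\eta].
\]
The field $u=[\tilde\xi,\tilde\eta]-\widetilde{[\xi,\eta]}$ is smooth on $\overline Y$ and zero on $\partial Y$, and $\bar\partial u$ vanishes there to second order. So $u$ vanishes to third order, and by Stokes' theorem $\bar\partial u$ is orthogonal to every bounded harmonic differential. This proves the bracket relation.

Finally, along the flow $\sup|V_{\nu_\xi}|\leq C$ and $\dot\ell=o(1)$. The hyperbolic metric thus changes by a bounded bi-Lipschitz factor. In the disc case the point $\pi(0)$ moves at bounded speed, by \eqref{ell} and interior regularity. These changes preserve admissibility.
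\end{proof}

\subsection{A priori estimates}
Fix a smooth $\beta:[0,\infty)\to[0,1]$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$, and let $\chi_\ep=\beta(r/\ep)$ for $\ep\leq1/4$. By \eqref{l1}, for large $g$,
\begin{equation}\label{cut}
|\nabla\chi_\ep|^2\leq C/\ep,\quad C\ep,\quad C_\ep
\end{equation}
at points where $r$ equals $\sys$, $1/\ell_i$, $\tau/R_g$ respectively. Hence \eqref{small} gives $\int|\nabla\chi_\ep|^2dP_q\leq C\ep+o(1)$.

On $(M^k,P_q)$, we let $\Delta$ denote the Friedrichs extension of the weighted Laplacian. Its resolvent $\calR=(1+\Delta)^{-1}$ is a contraction of $L^\infty$. Call a sequence of real functions $f$ in the domain of $\Delta$ \emph{tame} if $f$ and $\Delta f$ are uniformly bounded.

\begin{lem}\label{tame}
If $f$ is tame then, with integrals against $P_q$ and $C$ independent of $\ep$,
\begin{gather*}
\int_{\Omega_\ep}|\nabla^2f|^2+|\nabla f|^4\leq C_\ep,\qquad\int_{r\leq2\ep}|\nabla f|^2\leq C\ep+o(1),\\
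\int|\nabla\chi_\ep|^2|\nabla f|^2\leq C+o(1).
\end{gather*}
For regular $\nu$, the functions $\la\nabla f,V_\nu\ra$ are bounded in $H^1$ on admissible sets.
\end{lem}
\begin{proof}
The Dirichlet integral of $f$ is bounded. On $\Omega_{\ep/2}$ the logarithm of the weight is bounded, with bounded gradient, so the unweighted Laplacian of $f$ is bounded in $L^2$ there. Bochner's formula with the cutoff $\chi=\chi_{\ep/2}$, together with the Ricci bound, controls $\chi\nabla^2f$ in $L^2$. The $L^4$ bound follows from $\int\chi^2|\nabla f|^4=-\int f\dv(\chi^2|\nabla f|^2\nabla f)$ and Cauchy-Schwarz.

Pairing $\Delta f$ with $(1-\chi_{2\ep})^2f$ gives the second estimate. The third follows from the first two, \eqref{small} and \eqref{cut}. For the last assertion, use \eqref{cov}, and apply \eqref{fibre} to $\nabla f$ and to its covariant derivatives in an orthonormal frame.
\end{proof}

The third estimate is critical in its scaling. This is the four-dimensional borderline behaviour at the divisors observed in \cite{JMMV}.

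\section{Vectors of finite energy for the Witt algebra}
Let $H$ be a complex Hilbert space with a dense subspace $\calD$. Suppose that to each smooth vector field $\xi$ on the circle is associated a skew-symmetric operator $L(\xi):\calD\to H$, with $L(\xi)v$ linear and continuous in $\xi$. Extend $L$ complex linearly and set $L_n=iL(e^{in\theta}\partial_\theta)$. We make two assumptions.
\begin{enumerate}[(W1)]
\item $\sum_n(1+|n|)^{-3}\|L_nv\|^2<\infty$ for $v\in\calD$.
\item For each real trigonometric polynomial $\xi$ there is a strongly continuous unitary group $U_s$ which preserves $\calD$ and whose generator extends $L(\xi)$, and $L(\eta)U_s=U_sL((\exp s\xi)_*\eta)$ on $\calD$ for all $\eta$.
\end{enumerate}

\begin{thm}\label{witt}
Under these assumptions $L=0$.
\end{thm}

The exponent in (W1) cannot be raised. The representation on half-densities has $\|L_nv\|\sim|n|$, so it fails (W1) only logarithmically.

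Let $W\subset H$ be the completion of $\calD$ in the norm given by $\|v\|^2$ plus the sum in (W1). That sum is a squared Hilbert-Schmidt norm of $\xi\mapsto L(\xi)v$ on $H^{3/2}$. So each $U_s$ is bounded on $W$, and (W2) holds there. Differentiating (W2) gives the relations $[L_n,L_m]=(n-m)L_{n+m}$ and $L_n^*=L_{-n}$ in weak form:
\begin{equation}\label{weak}
\la L_{-m}v,L_{-n}w\ra-\la L_nv,L_mw\ra=(n+m)\la L_{n-m}v,w\ra\qquad(v,w\in W).
\end{equation}
The rotation group acts unitarily on $W$. Hence the spectral projections of the self-adjoint operator $L_0$ preserve $W$, and $L_n$ shifts the spectrum by $-n$. We say that $v$ has \emph{weights in} $I$ if $\mathbf 1_I(L_0)v=v$.

\subsection{A lowest weight inequality}
\begin{lem}\label{gomes}
There is an absolute constant $\delta>0$ such that, if $m\geq1$ and $v\in W$ has weights in $[m,2m]$, then
\[
\sum_{n\geq4m}n^{-3}\|L_nv\|^2\geq\delta\|v\|^2 .
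\]
\end{lem}
\begin{proof}
Let $\|v\|=1$ and $4m\leq N\leq8m$. The operators $A_k=L_{kN}/N$ satisfy the same relations as the $L_k$, and the spectrum of $A_0$ on $v$ lies in $[\frac18,\frac12]$. We claim that $\ep^2=\sum_{k\geq1}k^{-4}\|A_kv\|^2$ is bounded below by an absolute constant. The lemma follows by averaging over $N$, since a given $n$ equals $kN$ for at most $n/4m$ values of $N$.

Suppose $\ep\leq1$. By \eqref{weak}, $\|A_kv\|\leq C(1+k^2)$ for all $k\in\ZZ$. Let $U_s$ be the group generated by $A_{-1}-A_1$, and set
\[
w=s^{-1}\,\mathbf 1_{[9/8,3/2]}(A_0)\,U_sv\in W .
\]
Write $\approx$ for equality up to an error which tends to zero, uniformly, as $s\to0$ and $\ep/s\to0$. Taylor expansion in (W2) gives
\begin{align*}
A_1U_sv&=U_s(A_1+2sA_0)v+O(s^2),\\
A_2U_sv&=U_s(A_2+3sA_1-sA_3)v+O(s^2).
\end{align*}
Hence $A_1w\approx2A_0v$ and $A_2w\approx0$. Next, $\|w\|\leq s^{-1}\|U_sv-v\|\leq\|A_{-1}v\|+\ep$, while
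\[
\la w,A_{-1}v\ra=\la A_1w,v\ra\approx2\la A_0v,v\ra\approx\|A_{-1}v\|^2 .
\]
Thus $w\approx A_{-1}v$. Now \eqref{weak} gives
\begin{gather*}
\|A_{-2}v\|^2\approx\la4A_0v,v\ra,\qquad\la A_{-2}v,A_{-1}w\ra\approx\la6A_0v,v\ra,\\
\|A_{-1}w\|^2=\|A_1w\|^2+2\la A_0w,w\ra\approx\la(8A_0^2+4A_0)v,v\ra .
\end{gather*}
Therefore $\|3A_{-2}v-2A_{-1}w\|^2\approx\la(32A_0^2-20A_0)v,v\ra\leq-2$. This is impossible, which proves the claim.
\end{proof}

\subsection{A Bochner inequality}
Fix a compact interval $I\subset(0,\infty)$ and $t\geq1$. Set $a_n=n^3+tn$ and $\sigma=\sum_{n\geq1}n/a_n$. By \eqref{weak},
\begin{equation}\label{energy}
\calE_t(v):=\sum_{n\geq1}\frac{\|L_{-n}v\|^2}{a_n}=\sum_{n\geq1}\frac{\|L_nv\|^2}{a_n}+2\sigma\la L_0v,v\ra .
\end{equation}
So $\calE_t$ is a closed form on the vectors of $W$ with weights in $I$. Let $\Box$ be the associated operator.

\begin{lem}\label{boch}
Let $u$ lie in a bounded spectral subspace of $\Box$, and let $v_m=L_{-m}u$ for $m\geq1$. Then $v_m\in W$, and
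\[
\sum_{n\geq m\geq1}\frac{\|L_nv_m\|^2}{a_na_m}\leq\calE_t(u)^{1/2}\,\calE_t(\Box u)^{1/2}.
\]
\end{lem}
\begin{proof}
In this proof constants may depend on $t$ and $u$. The form $\calE_t$ is obtained by contracting the Hilbert-Schmidt map $\xi\mapsto L(\xi)v$ against a Fourier multiplier of order $-3$. The same is true of the inner product of $W$, which we may take to be
\[
Q(v)=\sum_{n\neq0}\|L_nv\|^2/|a_n|+\|L_0v\|^2+\|v\|^2,
\]
apart from its last term. Pushing such a multiplier forward by $\exp s\xi$ gives a smooth family of pseudodifferential operators of order $-3$. Hence $Q(U_s\cdot,U_s\cdot)$ and $\calE_t(U_s\cdot,U_s\cdot)$ are $\mathcal C^1$ families of bounded forms on $W$.

Now $Q(u,\cdot)=\la u',\cdot\ra$ with $u'=(2\Box-2\sigma L_0+L_0^2+1)u\in W$. It follows that
\[
Q(U_su-u,w)=\la U_su'-u',w\ra+O(s)\|w\|_W=O(s)\|w\|_W .
\]
The difference quotients of $U_su$ are thus bounded in $W$, and $v_m\in W$.

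Differentiate $\calE_t(U_su,w)$ in the same way, and take the complex linear combination of generators which gives $L_{-m}$. The derivative of the form is computed from the commutators $[L_{-n},L_{-m}]$ and $[L_m,L_{-n}]$. Its off-diagonal matrix entries combine by the cocycle identity
\begin{equation}\label{coc}
(2n+k)a_k=(2k+n)a_n+(k-n)a_{n+k},
\end{equation}
and we find, for $w\in W$,
\begin{equation}\label{comm}
\begin{split}
\calE_t(v_m,w)={}&\la L_{-m}\Box u,w\ra+\sum_{n\geq1}\frac{(2n+m)a_m}{a_na_{n+m}}\la v_{n+m},L_{-n}w\ra\\
&+\sum_{k=1}^m\frac{m+k}{a_k}\la v_k,L_{m-k}w\ra .
\end{split}
\end{equation}
With $w=v_m$, this shows that $\|v_m\|_W$ grows at most polynomially in $m$.

For $n,m,k\geq1$, and with $v_j=0$ for $j\leq0$, define
\[
B_{n,m}=L_nv_m-(n+m)v_{m-n},\qquad p_{n,k}=\frac{(2n+k)\re\la B_{n,n+k},v_k\ra}{a_na_{n+k}} .
\]
Put $w=v_m$ in \eqref{comm}, take real parts and divide by $a_m$. Rewrite the left side using \eqref{energy}. In the terms $k<m$ of the last sum put $n=m-k$, and use \eqref{coc} in the form
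\[
\frac{2k+n}{a_ka_m}=\frac{2n+k}{a_na_m}-\frac{k-n}{a_na_k}.
\]
The part with the antisymmetric coefficient simplifies, since $L_{-n}v_k-L_{-k}v_n=(k-n)v_m$. Expressing every remaining $L_nv_j$ through $B_{n,j}$, we obtain
\begin{multline*}
\sum_n\frac{\|B_{n,m}\|^2}{a_na_m}+\frac2{a_m}\Big(\sigma-\frac m{a_m}\Big)\la L_0v_m,v_m\ra\\
=\frac{\re\la L_{-m}\Box u,v_m\ra}{a_m}+\sum_np_{n,m}-\sum_{n+k=m}p_{n,k}+s_m\|v_m\|^2,
\end{multline*}
where
\[
s_m=\sum_{n\geq1}\frac{(2n+m)^2}{a_na_{n+m}}-\frac12\sum_{n+k=m}\frac{(k-n)^2}{a_na_k}
=\frac12\sum_{n\in\ZZ\setminus\{0,-m\}}\frac{(2n+m)^2}{a_na_{n+m}} .
\]
By \eqref{coc} the last summand equals
\[
\frac1{a_m}\Big(\frac{2j^2+jm-m^2}{a_j}-\frac{2n^2-nm-m^2}{a_n}\Big),\qquad j=n+m .
\]
Summing symmetrically gives $s_m=2m(\sigma-m/a_m)/a_m$. Since $\sigma\geq m/a_m$ and $L_0\geq m$ on $v_m$, we conclude that
\begin{equation}\label{each}
\sum_n\frac{\|B_{n,m}\|^2}{a_na_m}\leq\frac{\re\la L_{-m}\Box u,v_m\ra}{a_m}+\sum_np_{n,m}-\sum_{n+k=m}p_{n,k}.
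\end{equation}

It remains to show that the last two terms cancel on summation. Multiply \eqref{each} by $\omega_m=\exp(-\eta\log^2m)$, $0<\eta<1$, and sum over $m$. All series converge absolutely, by the polynomial bound on $\|v_m\|_W$. Writing $S=\sum\omega_m\|B_{n,m}\|^2/a_na_m$, we get
\[
S\leq\calE_t(u)^{1/2}\calE_t(\Box u)^{1/2}+\sum_{n,k}(\omega_k-\omega_{n+k})|p_{n,k}| .
\]
For $n\leq k$ we have $\omega_k-\omega_{n+k}\leq C\eta\,(n/k)\log(2k)\,\omega_k$ and $\omega_k^2/\omega_{n+k}\leq C\omega_k^{1/2}$. By Cauchy-Schwarz these terms contribute at most
\[
CS^{1/2}\Big(\sum_k\eta^2\log^3(2k)\,\omega_k^{1/2}\,k^{-3}\|v_k\|^2\Big)^{1/2}\leq C\eta^{1/4}S^{1/2}.
\]
For $n>k$ we move $L_n$ across the inner product, and use \eqref{weak}:
\begin{gather*}
|p_{n,k}|\leq Cn^{-5}\|v_{n+k}\|\,\|L_{-n}v_k\|+Cn^{-4}\|v_k\|^2,\\
\|L_{-n}v_k\|^2\leq\|B_{n,k}\|^2+Cnk\|v_k\|^2 .
\end{gather*}
These terms therefore contribute at most
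\begin{multline*}
C(1+S)^{1/2}\Big(\sum_{n>k}(\omega_k-\omega_{n+k})\frac{k^3}{n^7}\|v_{n+k}\|^2\Big)^{1/2}\\
+C\sum_{n>k}(\omega_k-\omega_{n+k})\frac{\|v_k\|^2}{n^4}.
\end{multline*}
Both sums are dominated by $C\sum m^{-3}\|v_m\|^2<\infty$, so they tend to zero with $\eta$. Let $\eta\to0$, and note that $B_{n,m}=L_nv_m$ for $n\geq m$.
\end{proof}

\subsection{Rigidity}
\begin{proof}[Proof of Theorem~\ref{witt}]
It suffices to show that $L_0=0$, since $L_n$ shifts its spectrum. If $L_0\neq0$, then after reflecting the circle if necessary there are nonzero vectors with weights in some compact $I\subset(0,\infty)$. Let $\mu(t)$ be the bottom of the spectrum of $\Box$. By dominated convergence $\mu(t)\to0$ as $t\to\infty$. By \eqref{energy}, $\mu(t)\geq2\sigma\min I\geq C^{-1}t^{-1/2}$. Hence there are arbitrarily large $t$ with $\mu(4t)\geq\mu(t)/3$.

Fix such a $t$, write $\mu=\mu(t)$, and take a unit vector $u$ in the spectral subspace of $\Box$ for $[\mu,1.01\mu]$. Let $\calE'=\sum_{m\geq\sqrt t/2}\|v_m\|^2/a_m$. For $m<\sqrt t/2$ we have $(m^2+t)/(m^2+4t)\leq5/17$. Therefore
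\[
\mu/3\leq\calE_{4t}(u)\leq\tfrac5{17}\cdot1.01\,\mu+\calE',
\]
and so $\calE'\geq\mu/30$. If $t$ is large and $m\geq\sqrt t/2$, then $v_m$ has weights in $[m,2m]$, and $a_n\leq2n^3$ for $n\geq4m$. Lemmas~\ref{gomes} and \ref{boch} give $\frac\delta2\calE'\leq(1.01\mu)^2$. Thus $\mu\geq\delta/100$, a contradiction.
\end{proof}

\section{Concentration of the gradient}
We now apply Theorem~\ref{witt} on the space $\calX$, for either model $Y$.

\begin{lem}\label{inv}
Let $F,G$ be sequences of functions on $\calX$ which have admissible supports and are bounded in $H^1$. Then $\la Z_\xi F,G\ra=o(1)$ for every $\xi$. If $\xi$ is a trigonometric polynomial and $\varphi_s$ is the flow of $Z_\xi$, then $\|F\circ\varphi_s-F\|_{L^2}=o(1)$.
\end{lem}
\begin{proof}
Form the Hilbert ultraproduct of the spaces $L^2(\calX)$. Its elements are bounded sequences modulo null sequences, with the limiting inner product. Let $\calD$ consist of the classes of sequences as in the statement, and let $H$ be its closure. Define $L(\xi)F$ as the orthogonal projection of the class of $Z_\xi F$ onto $H$. Since $\dv Z_\xi=o(1)$, we have $\la Z_\xi F,G\ra=-\la F,Z_\xi G\ra+o(1)$. So $L(\xi)$ is well defined on classes and is skew-symmetric.

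By \eqref{gram}, any finite number of the fields associated to $\cos n\theta$ and $\sin n\theta$ are asymptotically orthogonal, with squared lengths $O((1+n)^3)$. Bessel's inequality gives (W1).

By Lemma~\ref{fields}, $\varphi_s$ preserves admissibility, has bounded differential, and has Jacobian $1+o(1)$. So $U_sF=F\circ\varphi_s$ is a unitary group on $H$ preserving $\calD$, and it is Lipschitz in $s$ on each element of $\calD$. We may therefore pass to the limit in
\[
\la F\circ\varphi_s-F,G\ra=\int_0^s\la(Z_\xi F)\circ\varphi_{s'},G\ra\,ds',
\]
because the integrands are equicontinuous up to $o(1)$. Thus the generator of $U_s$ extends $L(\xi)$. Finally, with $\eta_s=(\exp s\xi)_*\eta$,
\[
\frac d{ds}\varphi_s^*Z_{\eta_s}=\varphi_s^*\big([Z_\xi,Z_{\eta_s}]-Z_{[\xi,\eta_s]}\big)=o(1),
\]
which gives (W2). Now apply Theorem~\ref{witt}.
\end{proof}

For a function $f$ on $M^k$ and a primitive closed geodesic $\gamma$, set
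\[
\partial_\gamma f=\frac{\la\nabla f,\nabla\ell_\gamma\ra}{c\ell_\gamma}.
\]

\begin{lem}\label{conc}
Let $f$ be tame on $(M^k,P_q)$. For all $\ep$ and $A$,
\begin{equation}\label{c1}
\int_{\Omega_\ep}\sum_{\ell_\gamma\leq A}\|\pi_\gamma^*\nabla f-(\partial_\gamma f)\nu^0\|_Y^2\,dP_q=o(1),
\end{equation}
where $\pi_\gamma$ is the annular covering associated to $\gamma$. Furthermore
\begin{equation}\label{c2}
\lim_{A\to\infty}\lim_g\int_{\Omega_\ep}\Big(|\nabla f|^2-\sum_{\ell_\gamma\leq A}c\ell_\gamma(\partial_\gamma f)^2\Big)dP_q=0 .
\end{equation}
\end{lem}
\begin{proof}
The weight is bounded above and below on each $\Omega_\ep$, so we may ignore it.

Take $Y$ to be the annulus. Using $\beta$, choose a cutoff $\chi'$ equal to one over $\Omega_\ep\cap\{\ell\leq A\}$, and a cutoff $\chi''$ equal to one on the support of $\chi'$. Both have admissible supports and bounded gradients. By Lemma~\ref{tame} and the moment bounds for the number of short geodesics, $F=\chi''f$ and $G=\chi'Z_\xi f$ are bounded in $H^1$. Lemma~\ref{inv} gives $\int\chi'|Z_\xi f|^2=o(1)$.

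Both orientations of $\gamma$ occur in $\calX$. By the spanning property in \S2.3, each Fourier mode of $\pi_\gamma^*\nabla f-(\partial_\gamma f)\nu^0$ therefore tends to zero in mean square. These differentials are bounded in mean square for the weight $e^{-3d/2}dA$, by \eqref{fibre}. On harmonic differentials, that norm is compactly stronger than $\|\cdot\|_Y$. This proves \eqref{c1}.

Next take $Y$ to be the disc. Regarding $\nabla f$ as a Beltrami differential on $X$, we claim that
\begin{equation}\label{thick}
\lim_{D\to\infty}\lim_g\int_{\Omega_\ep}\int_{\{z\in X:\,\inj(z)\geq D\}}|\nabla f(z)|^2\,dA\,dP=0 .
\end{equation}
If not, a diagonal argument gives $D_g\to\infty$ for which the double integral with $D=D_g$ has a positive limit. Let $\xi=\cos2\theta\,\partial_\theta$. Then $\nu_\xi$ is a multiple of $(1-|\zeta|^2)^2$, so $Z_\xi f$ is the real part of a constant multiple of $(\pi^*\nabla f)(0)$. Set
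\[
F=\chi_{\ep/2}\;\beta\big(2\inj(\pi(0))/D_g\big)\;Z_\xi f .
\]
The function $\log\inj(\pi(0))$ is $C_\ep$-Lipschitz, by the bound on $\sup|\mu|$ and \eqref{ell}. So $F$ is bounded in $H^1$ by Lemma~\ref{tame}, and its support is admissible. The flow of $Z_{\partial_\theta}$ rotates the frame, and a quarter turn changes the sign of $F$. By Lemma~\ref{inv}, $\|F\|_{L^2}=o(1)$. But $\|F\|_{L^2}^2$ dominates a fixed multiple of the double integral. This proves \eqref{thick}.

Over $\Omega_\ep$, the set $\{\inj<D\}$ is covered by neighbourhoods of bounded radius of the geodesics of length at most $2D$. By \eqref{c1}, its contribution to $\int|\nabla f|^2$ is at most $\int\sum_{\ell_\gamma\leq2D}c\ell_\gamma(\partial_\gamma f)^2+o(1)$. With \eqref{thick} this gives the upper bound in \eqref{c2}. The lower bound is \eqref{l2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{grad}]
Apply \eqref{l2} to $\mu=\Pi_A\nabla f$. Together with \eqref{c2}, this proves the assertion for the integral over $\Omega_\ep$. By Lemma~\ref{tame}, the complement contributes at most $C\ep+o(1)$.
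\end{proof}

\section{The eigenvalues}
We show that differentiation with respect to a short length lowers an eigenvalue by exactly $c$. The derivative is a function on a space with a marked geodesic, which is why we have allowed marked geodesics and weights.

\subsection{The limit operator}
Let $\calH_q$ be the closure of the uniformly bounded sequences in the Hilbert ultraproduct of the spaces $L^2(M^k,P_q)$. By truncation, it contains all sequences bounded in $L^4$. The resolvents induce a self-adjoint operator $\calR$ on $\calH_q$, with $0\leq\calR\leq1$.

Call a sequence $v$ \emph{moderate} if it is bounded in $L^4(\Omega_\ep)$ for each $\ep$, and $\lim_g\|v\|_{L^2(\Omega_\ep)}$ is bounded independently of $\ep$. The classes of $\chi_\ep v$ then converge, as $\ep\to0$, to an element $[v]\in\calH_q$. A \emph{test sequence} is one which is bounded in $H^1$ and supported in a fixed $\Omega_\ep$.

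\begin{lem}\label{remove}
Let $u$ and $v$ be moderate, with $\lim_g\|\nabla v\|_{L^2(\Omega_\ep)}$ bounded independently of $\ep$. If $\int\la\nabla v,\nabla G\ra=\int uG+o(1)$ for every test sequence $G$, then $\calR([u]+[v])=[v]$.
\end{lem}
\begin{proof}
Let $h$ be uniformly bounded, so that $G=\calR h$ is tame. Testing against $\chi_\ep G$ gives
\[
\int\chi_\ep v\,(h-G)=\int\chi_\ep uG+\int v\la\nabla\chi_\ep,\nabla G\ra-\int G\la\nabla v,\nabla\chi_\ep\ra+o(1).
\]
By Lemma~\ref{tame}, the last two integrals are at most $C\|v\|_{L^2(\ep\leq r<2\ep)}+C\ep^{1/2}+o(1)$. Let $g\to\infty$ and then $\ep\to0$. We obtain $\la[v],h\ra=\la[u]+[v],\calR h\ra$.
\end{proof}

\subsection{Lowering the eigenvalue}
Let $E(\ell)=(e^\ell-1)/\ell$. Its derivatives $E_j=\int_0^1s^je^{s\ell}ds$ are positive and decrease with $j\geq0$. Put $E_{-1}=1$, and for $j\geq0$ define
\[
m_j=\tfrac12\ell^{j+1}e^{-\ell}\Big(\frac{E_j}{E_{j-1}}\Big)^2,\qquad\psi_j=\frac{E_{j+1}E_{j-1}}{E_j^2},\qquad b_j=\frac{(\ell m_j)'}{m_j}.
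\]
Then $m_0=m$, $b_0=\ell\coth(\ell/2)$ and $m_{j+1}=\ell\psi_j^2m_j$. We claim that
\begin{equation}\label{ode}
-\ell\psi_j''-(b_j+1)\psi_j'-b_j'\psi_j=\psi_j .
\end{equation}
Indeed $\psi_j=\phi_j'$, where $\phi_0=-1/E$ and $\phi_j=\ell-j-1-E_{j-1}/E_j$ for $j\geq1$. So \eqref{ode} is obtained by dividing the identity $-(\ell m_j\psi_j)'=m_j\phi_j$ by $m_j$ and differentiating. For $j=0$ this identity follows from $2\ell m_0\psi_0=\ell-1+e^{-\ell}$. For $j\geq1$, Kummer's equation $\ell E_{j+1}+(j+1-\ell)E_j=jE_{j-1}$ shows that $z=E_j/E_{j-1}$ satisfies
\[
\ell(z'+z^2)=j-(j+1-\ell)z,\qquad2\ell m_j\psi_j=\ell^{j+1}e^{-\ell}\big(j-(j+1-\ell)z\big).
\]
The derivative of the last expression is $\ell^{j+1}e^{-\ell}(z+(j+1-\ell)z^2)=-2m_j\phi_j$.

For $\bj=(j_1,\dots,j_k)$ with all $j_i\geq1$, let $P_\bj$ and $\calH_\bj$ correspond to the weights $q_i=m_{j_i}/m_0$. These weights have the decay required in \S2.1. For $1\leq i\leq k+1$, let $\bj^i$ be obtained by raising $j_i$ by one, with the convention $j_{k+1}=0$. For a function $f$ on $M^k$ define
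\[
D_if=\partial_{\gamma_i}f/\psi_{j_i}(\ell_i).
\]
This is a function on $M^k$ if $i\leq k$, and on $M^{k+1}$ if $i=k+1$. In either case $dP_{\bj^i}=\ell_i\psi_{j_i}^2\,dP_\bj$. If $f$ is tame, then $D_if$ is moderate for $P_{\bj^i}$, by \eqref{l2} and Lemma~\ref{tame}. Over $\Omega_\ep$, every geodesic of bounded length is either marked or a possible choice of $\gamma_{k+1}$. Hence \eqref{c2} and Lemma~\ref{tame} give
\begin{equation}\label{iso}
\lim_g\int|\nabla f|^2\,dP_\bj=c\sum_{i=1}^{k+1}\|[D_if]\|^2 .
\end{equation}

\begin{lem}\label{ladder}
If $f$ and $\Delta f$ are tame for $P_\bj$, then in $\calH_{\bj^i}$
\[
\calR\big([D_i\Delta f]+(1-c)[D_if]\big)=[D_if].
\]
\end{lem}
\begin{proof}
Write $\ell=\ell_i$, $\psi=\psi_{j_i}$, $b=b_{j_i}$ and $V=\nabla\ell$. We first integrate against $P_\bj$, lifted to $M^{k+1}$ if $i=k+1$. By \eqref{l1}, on $\Omega_\ep$ we have $V\ell=c\ell+o(1)$, and the divergence of $V$ for this measure is $\dv V=cb(\ell)+o(1)$. For a test sequence $G$, integration by parts gives
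\begin{multline*}
\int\la\nabla(Vf),\nabla G\ra=\int(V\Delta f)G+2\int\Hess\ell(\nabla f,\nabla G)\\
+\int\dv V\,\big(G\Delta f-\la\nabla f,\nabla G\ra\big).
\end{multline*}
We treat the Hessian term using \eqref{l3} and \eqref{c1}. In the last term we replace $\dv V$ by $cb$, and integrate by parts once more. The result is
\[
\int\la\nabla(Vf),\nabla G\ra=\int(V\Delta f)G+\int\frac{(Vf)(VG)}\ell+c\int b'(Vf)G+o(1).
\]
Let $v=D_if$, so that $Vf=c\ell\psi v$, and replace $G$ by $\psi G/c$. This gives
\begin{multline*}
\int\ell\psi^2\la\nabla v,\nabla G\ra+\ell\psi\psi'\,V(vG)+c\big(\ell^2\psi'^2-\ell b'\psi^2\big)vG\\
=\int\ell\psi^2(D_i\Delta f)G+o(1).
\end{multline*}
Integrate the second term by parts. The coefficient of $vG$ becomes
\[
c\ell\psi\big(-\ell\psi''-(b+1)\psi'-b'\psi\big),
\]
which equals $c\ell\psi^2$ by \eqref{ode}. Thus
\begin{equation}\label{weq}
\int\la\nabla v,\nabla G\ra\,dP_{\bj^i}=\int(D_i\Delta f-cv)\,G\,dP_{\bj^i}+o(1).
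\end{equation}

To apply Lemma~\ref{remove} we need to bound $\nabla v$ independently of $\ep$. By Lemma~\ref{tame}, $\chi_\ep^2v$ is a test sequence. Inserting it in \eqref{weq} gives
\[
\int\chi_\ep^2|\nabla v|^2\leq C+4\int|\nabla\chi_\ep|^2v^2+o(1).
\]
We bound the last integral in the three cases of \eqref{cut}. Where $r=\sys$, it is at most $C\ep^{-1}\int_{r\leq2\ep}|\nabla f|^2dP_\bj\leq C+o(1)$, by \eqref{l2} and Lemma~\ref{tame}. Where $r$ is the reciprocal of a marked length, it is $O(\ep)$. Where $r=\tau/R_g$ it is $o(1)$, by \eqref{small} and the $L^4$ bound. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(a)]
Let $\Sigma_\bj$ be the set of $\lambda\geq0$ for which $(1+\lambda)^{-1}$ lies in the spectrum of $\calR$ on $\calH_\bj$. We claim that if $\lambda\in\Sigma_\bj$ and $\lambda>0$, then $\lambda-c\in\Sigma_{\bj^i}$ for some $i$.

Given $\delta>0$, choose a uniformly bounded real sequence $h$ whose class is a unit vector with $\|(1-(1+\lambda)\calR)h\|\leq\delta$. Let $f=(1+\lambda)^2\calR^2h$. Then $f$ and $\Delta f$ are tame, and so is
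\[
e=\Delta f-\lambda f=(1+\lambda)^2\,\calR\,(1-(1+\lambda)\calR)h .
\]
The Dirichlet integrals of $f$ and $e$ have limits $\lambda+O(\delta)$ and $O(\delta^2)$. By \eqref{iso}, $\|[D_ie]\|=O(\delta)$ for all $i$, while for some $i$ the vector $v=[D_if]$ satisfies $\|v\|^2\geq\lambda/(c(k+1))-O(\delta)$. Lemma~\ref{ladder} gives
\[
(1+\lambda-c)\calR v=v+O(\delta).
\]
Letting $\delta\to0$, we see that $1$ lies in the spectrum of $(1+\lambda-c)\calR$ on some $\calH_{\bj^i}$. Since $0\leq\calR\leq1$, this forces $\lambda\geq c$ and $\lambda-c\in\Sigma_{\bj^i}$, as claimed.

Starting from $k=0$, we can repeat this step for as long as the value remains positive, and it never becomes negative. So it reaches zero, and $\Sigma_\emptyset\subset c\ZZ_{\geq0}$. Choose a continuous $\phi\geq0$ on $[0,1]$ which equals one on $(1+K)^{-1}$ and vanishes at $0$ and at every $(1+cn)^{-1}$. Then $\phi(\calR)=0$ on $\calH_\emptyset$, and therefore
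\[
\lim_g\|\mathbf 1_K(\Delta)f_g\|\leq\lim_g\|\phi((1+\Delta)^{-1})f_g\|=0 .\qedhere
\]
\end{proof}

\subsection{Construction of eigenfunctions}
\begin{proof}[Proof of Theorem~\ref{main}(b)]
The operator $\mathsf L$ in \eqref{hyd} is symmetric on $\mathcal C_0^\infty(0,\infty)\subset L^2(m\,d\ell)$. Its null solutions $\coth(\ell/2)$ and $1$ fail to be square integrable at $0$ and at $\infty$ respectively. So both ends are in the limit point case, and $\mathsf L$ is essentially self-adjoint. It has the eigenfunctions
\[
e_n(\ell)=\frac{\ell}{e^\ell-1}\,L^{(1)}_{n-1}(\ell),\qquad\mathsf Le_n=cn\,e_n\quad(n\geq1),
\]
where $L^{(1)}_{n-1}$ is the Laguerre polynomial.

For $u_1,\dots,u_s\in\mathcal C_0^\infty(0,A)$, define a function on $M$ by
\[
I(u_1,\dots,u_s)=\sum_{S\subset\{1,\dots,s\}}\ \prod_{i\notin S}\Big(-\int u_im\,d\ell\Big)\sum_{(\gamma_i)_{i\in S}}\ \prod_{i\in S}u_i(\ell_{\gamma_i}),
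\]
where the inner sum is over tuples of distinct primitive geodesics. These functions are bounded in $L^4$. By the Poisson limit theorem, their inner products converge to those of multiple Poisson integrals. Hence $I$ defines an isometry from the symmetric Fock space over $L^2(m\,d\ell)$ into $\calH_\emptyset$ \cite[Chapter 12]{LP}.

Since $\int(\mathsf Lu)\,m\,d\ell=0$, \eqref{l1} shows that on $\Omega_\ep$
\[
\Delta I(u_1,\dots,u_s)=\sum_iI(u_1,\dots,\mathsf Lu_i,\dots,u_s)+o(1)(1+N_A)^s .
\]
It also shows that $|\nabla I|\leq C(1+N_A)^s$ there, with $C$ independent of $\ep$. So Lemma~\ref{remove} applies. Approximating each $e_n$ in the graph norm of $\mathsf L$, we find that $I(e_{n_1},\dots,e_{n_s})$ is an eigenvector of $\calR$ with eigenvalue $(1+c\sum n_i)^{-1}$. The partitions of $n$ thus give $p(n)$ nonzero orthogonal eigenvectors with eigenvalue $(1+cn)^{-1}$. Each is a limit of uniformly bounded functions of the short lengths. The spectral theorem now gives the assertion.
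\end{proof}

\end{document}
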